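\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\un}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

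\title{Optimal One-Pass Low Rank Approximation in Schatten Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\allowdisplaybreaks

\begin{abstract}
We determine the space complexity of $(1+\eps)$-approximate rank-$k$ approximation in the Schatten $p$-norm in one pass over a turnstile stream. This answers a question of Bakshi, Clarkson and Woodruff. For an $m\times n$ matrix with $m\ge n\ge 2k$ and any $\eps\in(0,1]$, the complexity is $\Theta_p(\min\{mn,M\}\log m)$ bits, where $M=mk/\eps$ for $1\le p\le2$ and $M=n^{1-2/p}k^{2/p}(m\eps^{-2/p}+k\eps^{-2})$ for $p>2$. In particular, the nuclear norm costs no more than the Frobenius norm: $O(nk/\eps)$ words suffice for an $n\times n$ matrix, where the previous bound was $\tilde O(nk^2/\eps^3)$. For approximation factors of at least $2$, we determine the complexity of every unitarily invariant norm up to an absolute constant. The analysis refines Li and Woodruff's splitting of a Schatten norm into a Ky Fan head and a tail.
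\end{abstract}

\section{Introduction}
Many large matrices are never stored. They arrive as a sequence of additive updates to their entries, and a low-rank approximation has to be produced from a small summary built in a single pass. When the error of approximating $A\in\R^{m\times n}$ ($m\ge n$) is measured in the Frobenius norm, the size of this summary is well understood. Clarkson and Woodruff~\cite{CW09} showed that a $(1+\eps)$-approximate rank-$k$ factorization needs $\Omega(mk/\eps)$ words, and Boutsidis, Woodruff and Zhong~\cite{BWZ16} achieved $O(mk/\eps+\poly(k/\eps))$ words.

We study the same problem for the Schatten $p$-norm $\norm{\cdot}_p$, the $\ell_p$-norm of the vector of singular values. By Mirsky's theorem the truncated singular value decomposition (SVD) $A_k$ is optimal for every $p$, but the near-optimal solutions depend on $p$.

\begin{definition}[One-pass Low-rank Approximation]\label{def:problem}
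Let $m\ge n\ge 2k$, $p\in[1,\infty)$ and $\eps\in(0,1]$. An $m\times n$ matrix $A$ starts at zero and receives updates $A_{ij}\gets A_{ij}+\delta$ with $\delta\in\mathbb Z$. Its entries never exceed $m^{12}$ in absolute value.\footnote{Any larger constant exponent gives the same results. A word has $O(\log m)$ bits.} After one pass the algorithm must output factors of a matrix $X$ of rank at most $k$ such that, with probability at least $2/3$,
\begin{equation}\label{eq:goal}
\norm{A-X}_p\le(1+\eps)\norm{A-A_k}_p .
\end{equation}
Its \emph{space} is the number of bits it carries from one update to the next. It may read a random string free of charge (Remark~\ref{rem:random} removes this assumption).
\end{definition}

Li and Woodruff~\cite{LW20} gave the first input-sparsity time algorithms achieving \eqref{eq:goal} for $p\ne2$. They did not consider streams. Bakshi, Clarkson and Woodruff~\cite[Appendix~C]{BCW22} observed that their method yields one-pass algorithms. For $n\times n$ matrices the resulting space bound is $\tilde O(nk^2/\eps^3)$ when $p=1$, and it contains the term $kn^{2-2/p}/\eps^2$ when $p>2$. They left open the optimal one-pass space complexity for $p\neq 2$.

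The closest lower bounds that we know of concern restricted algorithms. A result of Kacham and Woodruff~\cite{KW23} implies that a $2$-approximation needs $n^{2-O(1/p)}/\poly(\log n)$ non-adaptive real linear measurements. Price and Xun~\cite{PX24} proved a related bound for mergeable summaries that approximate a top eigenvector. Neither result gives the dependence on $k$ or $\eps$.

\paragraph{Our Contributions} We settle the question for every $p$, with matching bounds in all of $m,n,k$ and $\eps$.

\begin{theorem}[combination of Theorems~\ref{thm:small}, \ref{thm:large} and~\ref{thm:lower}]\label{thm:main}
The space complexity of one-pass low-rank approximation is $\Theta(M_p\log m)$ bits, where
\[
M_p=\begin{cases}
\min\Big\{mn,\ \dfrac{mk}{\eps}\Big\}, & 1\le p\le 2;\\[3mm]
\min\Big\{mn,\ \dfrac{mn^{1-2/p}k^{2/p}}{\eps^{2/p}}+\dfrac{n^{1-2/p}k^{1+2/p}}{\eps^{2}}\Big\}, & p>2.
\end{cases}
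\]
The implied constants are functions of $p$ alone. The lower bound holds even if the algorithm only has to output a rank-$k$ orthogonal projection $P$ such that $X=PA$ satisfies \eqref{eq:goal}.
\end{theorem}

Thus all $p\in[1,2]$ have the same complexity. Even for $p=2$, the theorem removes the additive term $\poly(k/\eps)$ from the space bound of~\cite{BWZ16}. For square matrices it also shows that finding a subspace is as hard as finding both factors.

For $p>2$ there are two sources of difficulty. The first term of $M_p$ is the cost of finding $k$ directions that stand out from a flat spectrum. The second is the cost of choosing the best $k$ among $2k$ directions whose singular values are almost tied. When $m=n$, the second term takes over at $\eps=(k/n)^{1/2+1/(2p-2)}$ and reaches $n^2$ at $\eps=(k/n)^{1/2+1/p}$. The two thresholds coincide at $p=2$, which is why this regime does not occur for the Frobenius norm.

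Section~\ref{sec:general} treats every unitarily invariant norm and every approximation factor $\alpha\ge2$, again with matching bounds. Our results concern space only. We have not optimized the update time, which is linear in the size of the sketch.

\paragraph{Technical Overview.} We start from the main idea of Li and Woodruff~\cite{LW20}. They split the Schatten norm of the residual into a Ky Fan head, on which the sketch must be accurate, and a tail, which a rank-$k$ correction can barely change. Their head has $k/\eps$ singular values and each is charged the error of the sketch. We keep the split, but change the sketch and charge only $O(k)$ singular values.

Our sketch turns the stream into a sample $\tilde A=A+\nu G$, where $G$ is standard Gaussian, and we output $\tilde A_k$. The sample is a crude Frobenius-norm approximation plus an unbiased estimate of its residual. Such corrections are standard in trace regression (see, e.g.,~\cite{CK18}), and truncating a noisy copy of $A$ goes back to Achlioptas and McSherry~\cite{AM07}.

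The noise has operator norm about $\nu\sqrt m$. Perturbation bounds in terms of this norm alone, such as those in~\cite{AM07,DWS17}, are too weak for us. We show that a head of dimension $r$ feels only noise of size $\nu\sqrt r$. The rest of the noise moves the head singular values along a common increasing function, so it does not affect which directions are selected. This effect is familiar for spiked random matrices~\cite{BN12,OVW18}. We need a version with a full-rank tail and no spectral gap. On the tail, the first-order effect of the noise is small, and a second-order expansion gives the required bound.

For the lower bounds we hide a Gaussian signal in one of many blocks of a Gaussian matrix, in the spirit of the sparse recovery bounds of Price and Woodruff~\cite{PW11}. The head--tail split, used in the opposite direction, shows that a correct output reveals the signal. We do not use the general reductions from turnstile algorithms to linear sketches~\cite{LNW14,JLY26}. Instead we add a uniformly random mask to the input and delete it at the end. The entropy of the memory then satisfies a diminishing-returns inequality like the one for sums of independent variables~\cite{KV83,Mad08}. Summing over blocks gives $M_p$, and summing over geometric scales, as in~\cite{CW09}, gives the factor $\log m$.

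\section{Preliminaries}

\paragraph{Notation} The singular values of $B$ are $\sigma_1(B)\ge\sigma_2(B)\ge\cdots$, padded with zeros. We write $\norm{B}$ for the operator norm, $\ip{B}{B'}=\tr(B^TB')$, and $\norm{B}_{(p,r)}^p=\sum_{i\le r}\sigma_i(B)^p$ for the Ky Fan head. The function $\Phi(B)=\norm{B}_p^p$ is convex. Its gradient (a subgradient when $p=1$) is $\nabla\Phi(B)=p\sum_{\sigma_i>0}\sigma_i^{p-1}u_iv_i^T$, where $B=\sum_i\sigma_iu_iv_i^T$ is an SVD. The \emph{dilation} of $B$ is the symmetric matrix $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$. All projections are orthogonal.

The letters $c,C$ denote positive constants that may change from line to line. They depend only on $p$, and are absolute in statements that do not involve $p$. A matrix or vector written as $O(\eta)$ has norm at most $C\eta$. Information is measured in nats. We assume that $m$ exceeds a large constant, since otherwise all our bounds are $\Theta(1)$.

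\paragraph{Toolkit} We use the inequalities of Weyl, Mirsky and von Neumann freely; see~\cite{Bha97}. The following Gaussian estimates are standard. The first two follow from Chevet's inequality and Gaussian concentration. The bilinear bound in (iii) follows by applying (ii) twice, and the quadratic one follows from the Hanson--Wright inequality and a union bound over a $1/4$-net.

\begin{lemma}[Gaussian Matrices, see \cite{Ver18}]\label{lem:gauss}
Let $G,G'$ be independent standard Gaussian matrices with $r$ columns, and let $K$ be a fixed matrix of compatible size.
\begin{enumerate}
\item[(i)] If $G$ has $m\ge r$ rows, then $\Pr\{\norm G>2\sqrt m+x\}\le e^{-x^2/2}$ for $x\ge0$.
\item[(ii)] $\E\norm{KG}^2\le C(\norm K_F^2+r\norm K^2)$.
\item[(iii)] Both $\E\norm{G^TKG'}$ and, for symmetric $K$, $\E\norm{G^TKG-\tr(K)I}$ are at most $C(\sqrt r\norm K_F+r\norm K)$.
\end{enumerate}
\end{lemma}

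\begin{lemma}[Bicriteria Frobenius Approximation {\cite[Theorem 4.7]{CW09}}]\label{lem:cw}
For every $\ell$ there are random sign matrices $R_1$ of size $O(\ell)\times m$ and $R_2$ of size $n\times O(\ell)$ such that, for each fixed $A$, the matrix $B=AR_2(R_1AR_2)^+R_1A$ satisfies $\norm{A-B}_F\le2\norm{A-A_\ell}_F$ with probability at least $0.99$.
\end{lemma}

Part (i) of the next lemma is the head--tail split of~\cite{LW20}. Part (ii) says that a perturbation of low rank is charged only to a Ky Fan head.

\begin{lemma}[Head and Tail]\label{lem:split}
(i) If $\rk X\le k$, then $\Phi(A-X)\le\norm{A-X}_{(p,2k)}^p+\Phi(A-A_k)$.

(ii) If $\rk\Delta\le q$, then $\Phi(B+\Delta)\le\Phi(B)+C\norm\Delta\sum_{i\le q}\sigma_i(B)^{p-1}+Cq\norm\Delta^p$, where $0^0=1$.
\end{lemma}
\begin{proof}
For (i), use $\sigma_{i+k}(A-X)\le\sigma_i(A)$ for $i>k$. For (ii), convexity and von Neumann's inequality give
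$\Phi(B+\Delta)-\Phi(B)\le\ip{\nabla\Phi(B+\Delta)}{\Delta}\le p\norm\Delta\sum_{i\le q}(\sigma_i(B)+\norm\Delta)^{p-1}$.
\end{proof}

We shall also use a form of Fano's inequality that has no additive loss.

\begin{lemma}\label{lem:fano}
Suppose that an event determined by random variables $(S,P)$ has probability at least $0.6$, and that it has probability at most $\frac12e^{-x}$ when $P$ is replaced by any fixed value, where $x\ge 0$. Then $I(S;P)\ge x/5$.
\end{lemma}
\begin{proof}
By data processing, $I(S;P)$ is at least the relative entropy of a coin of bias $0.6$ with respect to a coin of bias $q=\frac12e^{-x}$. This is nonnegative at $x=0$, and its derivative in $x$ is $(0.6-q)/(1-q)\ge1/5$.
\end{proof}

\begin{algorithm}[t]
\caption{One-pass low-rank approximation with parameters $\ell\le n$ and $s\le mn$}\label{alg:main}
\begin{algorithmic}[1]
\STATE Draw $R_1,R_2$ as in Lemma~\ref{lem:cw}, and independent standard Gaussian $G_0,\dots,G_s\in\R^{m\times n}$
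\STATE $\bar G_i\gets G_i$ with its entries clipped to $[-m^2,m^2]$ and rounded to multiples of $m^{-10}$
\STATE During the stream, maintain $R_1A$, $AR_2$ and $\ip{\bar G_i}{A}$ for $0\le i\le s$
\STATE $B\gets AR_2(R_1AR_2)^+R_1A$, and $y_i\gets\ip{\bar G_i}{A}-\ip{\bar G_i}{B}$ for $0\le i\le s$
\STATE $\nu_0\gets L|y_0|/\sqrt s$, where $L$ is a large absolute constant
\STATE $\tilde A\gets B+\frac1s\sum_{i=1}^sy_i\bar G_i+\nu_0G'$, where $G'$ is a fresh standard Gaussian matrix
\RETURN the factors of $\tilde A_k$
\end{algorithmic}
\end{algorithm}

\section{Case $p\le 2$}\label{sec:small}
Algorithm~\ref{alg:main} stores $O(m\ell+s)$ counters of $O(\log m)$ bits each. If our choice of parameters has $\ell>n$ or $s>mn$, we store $A$ instead. The first three lemmata of this section hold for all $p\ge1$. We begin with the distribution of $\tilde A$.

\begin{lemma}\label{lem:sketch}
The matrix $\tilde A$ can be coupled with a random $\nu\ge0$ and a standard Gaussian matrix $G$ independent of $\nu$ so that, with probability at least $0.95$,
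\[
\tilde A=A+\nu G\qquad\text{and}\qquad \nu\le C\norm{A-A_\ell}_F/\sqrt s .
\]
\end{lemma}
\begin{proof}
Fix $R_1,R_2$ for which Lemma~\ref{lem:cw} succeeds and put $Z=A-B$. If $Z=0$, then $\tilde A=A$ and we take $\nu=0$. Otherwise rescale so that $\norm Z_F=1$. Let $g_i=\ip{G_i}{Z}$ and $\xi=\frac1s\sum_{i=1}^sg_i^2$. Each of the following holds with probability at least $0.99$: $c\le|y_0|\le C$; $|\xi-1|\le15/\sqrt s$; and $\norm{G_i}_F\le m^2$ for all $i$. Fix $G_0$ satisfying the first, so that $cL\le\nu_0\sqrt s\le CL$.

On the third event $\norm{\bar G_i-G_i}_F\le m^{-9}$, so $\frac1s\sum_iy_i\bar G_i$ is within Frobenius distance $O(m^{-7})$ of $\hat Z=\frac1s\sum_ig_iG_i$. Since $\nu_0\ge cL/m$, replacing it by $\hat Z$ changes the law of $\tilde A$ given the $G_i$ by $O(1/L)$ in total variation.

Now condition only on $g_1,\dots,g_s$. Then $\hat Z+\nu_0G'$ is Gaussian with mean $\xi Z$. Its variance is $\nu_0^2$ along $Z$ and $\nu^2:=\nu_0^2+\xi/s$ in every orthogonal direction. Its law differs from that of $Z+\nu G$ only in the coordinate along $Z$, which is $N(\xi,\nu_0^2)$ instead of $N(1,\nu^2)$. On the second event these two laws are within $O(1/L)$ in total variation, and $\nu=O(L/\sqrt s)$. Choose $L$ so that the two total variation errors sum to at most $0.01$.
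\end{proof}

From now on $\tilde A=A+E$, where $E=\nu G$ and $\nu$ is fixed. By rotational invariance we may work in the singular bases of $A$. The next two lemmata concern a splitting into an $r\times r$ diagonal head $\Sigma$ and a tail $T$, with numbers $\sigma,\tau>0$ such that
\begin{equation}\label{eq:setting}
A=\diag(\Sigma,T),\qquad \norm T\le\sigma/10,\qquad \sigma\ge100\tau,\qquad\tau\ge5\nu\sqrt m .
\end{equation}
Put $\eta=\nu\sqrt r$. The subscripts $1$ and $2$ refer to head and tail coordinates. Listing the $2r$ head coordinates first, the dilation of $\tilde A$ is
\[
\cA=\begin{pmatrix}\cH+\cE&\cC^T\\ \cC&\cN\end{pmatrix},\qquad
\cC=\begin{pmatrix}0&E_{21}\\E_{12}^T&0\end{pmatrix},
\]
where $\cH,\cE,\cN$ are the dilations of $\Sigma$, $E_{11}$ and $N=T+E_{22}$. The Schur complement of $\cA-xI$ on the head is
\[
\cS(x)=\cH+\cE-xI+\cC^T(xI-\cN)^{-1}\cC .
\]
Call $(U,\Lambda,V)$ a \emph{leading system} if $U,V$ have orthonormal columns, $\Lambda$ is diagonal with entries at least $\sigma/2$, $\tilde AV=U\Lambda$ and $\tilde A^TU=V\Lambda$.

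\begin{lemma}\label{lem:iso}
Assume \eqref{eq:setting}. With probability at least $0.99$, we have $\norm E\le\tau$ and there are functions $a,b$ on $[\sigma/2,\infty)$, with $a(x),b(x)\in[x/2,x]$ and $a',b'\ge1$, such that the following hold.
\begin{enumerate}
\item[(a)] $\cS(x)=\cH-\diag(a(x)I_r,b(x)I_r)+O(\eta)$ for all $x\ge\sigma/2$.
\item[(b)] Every leading system has $\norm{U_2\Lambda},\norm{V_2\Lambda}\le2\tau$. Hence $\norm{U_2},\norm{V_2}\le4\tau/\sigma$, and $U_1,V_1$ have full column rank with singular values in $[1/2,1]$.
\item[(c)] Every leading system has $\Sigma V_1=U_1a(\Lambda)+O(\eta)$ and $\Sigma U_1=V_1b(\Lambda)+O(\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gauss}(i), $\norm E\le\tau$ except with probability $e^{-9m/2}$, and then $\norm N\le\sigma/8$. Condition on any $N$ with $\norm N\le\sigma/8$; the other blocks of $E$ are independent of $N$. For $j=2i$, the matrix $\cC^T\cN^j\cC$ is block diagonal with blocks $E_{12}(N^TN)^iE_{12}^T$ and $E_{21}^T(NN^T)^iE_{21}$. For $j=2i+1$, it is the dilation of $E_{12}(N^TN)^iN^TE_{21}$. Lemma~\ref{lem:gauss}(iii) therefore gives
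\[
\cC^T\cN^j\cC=\diag(a_jI_r,b_jI_r)+\Xi_j,\qquad 0\le a_j,b_j\le\nu^2m\norm N^j,\qquad\E\norm{\Xi_j}\le C\nu^2\sqrt{mr}\norm N^j .
\]
Since $\nu\sqrt m\le\sigma/500$ and $\E\norm{E_{11}}\le C\eta$, Markov's inequality shows that with probability at least $0.995$,
\begin{equation}\label{eq:fluct}
\norm{E_{11}}+\sum_{j\ge0}(2/\sigma)^{j+1}\norm{\Xi_j}\le C\eta .
\end{equation}
Define $a(x)=x-\sum_ja_jx^{-j-1}$ and $b(x)=x-\sum_jb_jx^{-j-1}$. The bounds on $a_j,b_j$ give the stated properties of $a,b$. Expanding $(xI-\cN)^{-1}$ as a power series and using \eqref{eq:fluct} gives (a).

For a leading system let $Y_1=\binom{U_1}{V_1}$, $Y_2=\binom{U_2}{V_2}$ and $Y=\binom{Y_1}{Y_2}$. Then $\cA Y=Y\Lambda$ and $Y^TY=2I$. The tail rows read $Y_2\Lambda=\cC Y_1+\cN Y_2$, and iterating gives
\begin{equation}\label{eq:series}
Y_2\Lambda=\sum_{j\ge0}\cN^j\cC Y_1\Lambda^{-j}.
\end{equation}
The right-hand side has norm at most $\sqrt2\,\tau\sum_j4^{-j}\le2\tau$, which proves (b). The head rows read $\cH Y_1=Y_1\Lambda-\cE Y_1-\cC^TY_2$. Substituting \eqref{eq:series} and using \eqref{eq:fluct} proves (c).
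\end{proof}

We can now separate the error on the head from the error on the tail. Write $\bar T=\diag(0,T)$, and pad $r\times r$ matrices with zeros when they are added to $m\times n$ matrices.

\begin{lemma}\label{lem:head}
Assume \eqref{eq:setting}, the conclusion of Lemma~\ref{lem:iso}, and $\sigma_k(A)\ge\sigma$. There are matrices $\Delta,\Delta'$ of rank at most $3k$ and norm at most $C\eta$, and a matrix $D$ of rank at most $2k$ and norm at most $12\tau$ that agrees with $-\tilde A_k$ outside the head block, such that
\begin{equation}\label{eq:head}
\Phi(A-\tilde A_k-\Delta)\le\Phi(A-A_k+\Delta')+\Phi(\bar T+D)-\Phi(\bar T).
\end{equation}
\end{lemma}
\begin{proof}
Write $\tilde A_k=U\Lambda V^T$ and $z=\sigma_k(\tilde A)$. This is a leading system because $z\ge\sigma-\tau$. Let $P,Q$ be the projections onto the column spaces of $U_1,V_1$, and set
\[
K=P\Sigma Q,\qquad K'=(I-P)\Sigma(I-Q),\qquad\Delta=\Sigma-K-K'=(I-P)\Sigma Q+P\Sigma(I-Q).
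\]
Then $\rk\Delta\le2k$, and $\norm\Delta\le C\eta$ by (b) and (c). With $\gamma=\sqrt{a(z)b(z)}$, we claim that
\begin{equation}\label{eq:order}
\sigma_k(K)\ge\gamma-C\eta\qquad\text{and}\qquad\norm{K'}\le\gamma+C\eta .
\end{equation}

For the first inequality let $\kappa=\sigma_k(K)$. Take unit vectors $u,v$ in the ranges of $P,Q$ with $Kv=\kappa u$ and $K^Tu=\kappa v$. Then $u^T\Sigma V_1=\kappa v^TV_1$ and $v^T\Sigma U_1=\kappa u^TU_1$. The functions $a,b$ are increasing and $\norm{u^TU_1},\norm{v^TV_1}\ge1/2$, so (c) gives
\[
(\kappa+C\eta)\norm{v^TV_1}\ge a(z)\norm{u^TU_1},\qquad(\kappa+C\eta)\norm{u^TU_1}\ge b(z)\norm{v^TV_1}.
\]
Multiplying these yields $\kappa+C\eta\ge\gamma$.

For the second inequality assume $K'\ne0$, and now let $u,v$ be top unit singular vectors of $K'$. Thus $U_1^Tu=V_1^Tv=0$ and $u^T\Sigma v=\norm{K'}$. Set
\[
\theta=\Big(\frac{b(z)}{a(z)}\Big)^{1/4},\qquad w_1=\binom{\theta u}{v/\theta},\qquad w=\binom{w_1}{(zI-\cN)^{-1}\cC w_1}.
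\]
Then $\norm w\le C$ and $(\cA-zI)w=\binom{\cS(z)w_1}{0}$. By (a),
\[
w^T(\cA-zI)w=2\norm{K'}-2\gamma+O(\eta).
\]
With $Y$ as in the preceding proof, (a) and (c) also give
\[
(\Lambda-zI)Y^Tw=Y_1^T\cS(z)w_1=U_1^T\Sigma v/\theta+\theta V_1^T\Sigma u+O(\eta)=O(\eta).
\]
The columns of $Y/\sqrt2$ are the top $k$ eigenvectors of $\cA$, so $\cA-zI\preceq\frac12Y(\Lambda-zI)Y^T$. Hence $w^T(\cA-zI)w\le C\eta$, which proves \eqref{eq:order}.

View $K$ as a map between the ranges of $Q$ and $P$, and obtain $K''$ by raising each of its $k$ singular values by $2C\eta$. By \eqref{eq:order}, $K''$ is a best rank-$k$ approximation to $K'+K''$. Moreover $K'+K''=\Sigma+\Delta'$, where $\Delta'=K''-K-\Delta$ has rank at most $3k$ and norm $O(\eta)$. Mirsky's theorem gives $\Phi(K')\le\Phi(\Sigma+\Delta'-\Sigma_k)$, that is,
\begin{equation}\label{eq:mirsky}
\Phi(K')+\Phi(\bar T)\le\Phi(A-A_k+\Delta').
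\end{equation}

Finally let $D=K-\tilde A_k$, so that $A-\tilde A_k-\Delta=K'+(\bar T+D)$. These two summands have orthogonal column spaces and orthogonal row spaces. So $\Phi$ is additive on them, and \eqref{eq:head} follows from \eqref{eq:mirsky}. The blocks $D_{12},D_{21},D_{22}$ have norm at most $2\tau$ by (b). The head rows of $\tilde AV=U\Lambda$ give $\norm{\Sigma V_1-U_1\Lambda}\le\tau$, so
\[
D_{11}V_1=P(\Sigma V_1-U_1\Lambda)+U_1\Lambda V_2^TV_2
\]
has norm at most $3\tau$. As $D_{11}=D_{11}Q$, we get $\norm{D_{11}}\le6\tau$ and $\norm D\le12\tau$.
\end{proof}

We now fix the parameters. Suppose that
\begin{equation}\label{eq:noise}
\norm{A-A_k}_p=1,\qquad k\le\eps n,\qquad\nu\le\min\Big\{\frac{(\eps/k)^{1/p}}{\sqrt m},\ \frac{\eps}{k^{1/2+1/p}}\Big\}.
\end{equation}
Set $\tau=5(\eps/k)^{1/p}$ and $\sigma=\sigma_{k+1}(A)$. When $\sigma\ge100\tau$, let the head consist of the singular values larger than $\sigma/10$. Then \eqref{eq:setting} holds and $k<r\le k+(10/\sigma)^p$.

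\begin{lemma}\label{lem:tailsmall}
Let $p\le2$. Assume \eqref{eq:noise}, $\sigma\ge100\tau$ and the conclusion of Lemma~\ref{lem:iso}. Then $\Phi(\bar T+D)\le\Phi(\bar T)+C\eps$.
\end{lemma}
\begin{proof}
For $p\le 2$ the Clarkson--McCarthy inequality~\cite{McC67} states that $\Phi(\bar T+D)+\Phi(\bar T-D)\le2\Phi(\bar T)+2\Phi(D)$. Bounding $\Phi(\bar T-D)$ from below by convexity, we obtain
\[
\Phi(\bar T+D)-\Phi(\bar T)\le\ip{\nabla\Phi(T)}{D_{22}}+2\Phi(D).
\]
The block $D_{22}=-U_2\Lambda V_2^T$ has rank at most $k$ and norm at most $8\tau^2/\sigma$. So the right-hand side is at most $Ck\tau^2\sigma^{p-2}+Ck\tau^p\le Ck\tau^p\le C\eps$.
\end{proof}

\begin{lemma}\label{lem:denoise}
Let $p\le2$ and assume \eqref{eq:noise}. With probability at least $0.98$, $\Phi(A-\tilde A_k)\le1+C\eps$.
\end{lemma}
\begin{proof}
We write the proof so that $p\le2$ is needed only for Lemma~\ref{lem:tailsmall}. When $\norm E\le\tau$, Weyl's inequality gives $\norm{A-\tilde A_k}\le\sigma+2\tau$. If $\sigma<100\tau$, Lemma~\ref{lem:split}(i) then gives $\Phi(A-\tilde A_k)\le1+2k(102\tau)^p\le1+C\eps$.

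Suppose that $\sigma\ge100\tau$. We claim that if $\Phi(B)\le C$ and $\norm B\le C\sigma$, then adding to $B$ a matrix of rank at most $3k$ and norm $O(\eta)$ increases $\Phi$ by $O(\eps)$. Since $\eta\le\tau$, we have $k\eta^p\le C\eps$. By Lemma~\ref{lem:split}(ii) and H\"older's inequality, it remains to bound
\[
\beta=\nu\sqrt r\,\min\{k^{1/p},\,k\sigma^{p-1}\}.
\]
If $k\sigma^p\ge1$, then $r\le Ck$ and $\beta\le C\nu k^{1/2+1/p}\le C\eps$. Otherwise $r\le C\sigma^{-p}$ and $\beta\le C\nu k\sigma^{p/2-1}$. For $p\ge2$ this is again at most $C\nu k^{1/2+1/p}$. For $p<2$ we use $\sigma\ge\tau$, $\nu\le\tau/\sqrt m$ and $k\le\eps m$ to get $\beta\le Ck\tau^{p/2}/\sqrt m\le C\sqrt{\eps k/m}\le C\eps$. This proves the claim.

Apply the claim to $B=A-A_k$ and $\Delta'$. Together with Lemmata~\ref{lem:head} and~\ref{lem:tailsmall}, it gives $\Phi(A-\tilde A_k-\Delta)\le1+C\eps$. Applying the claim to $B=A-\tilde A_k-\Delta$ and $\Delta$ finishes the proof.
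\end{proof}

This gives the main theorem of the section.

\begin{theorem}\label{thm:small}
Let $p\in[1,2]$. There is a one-pass algorithm that uses $O(M_p\log m)$ bits and satisfies \eqref{eq:goal} with probability at least $0.9$.
\end{theorem}
\begin{proof}
It suffices to achieve the factor $1+C\eps$, since rescaling $\eps$ changes $M_p$ by a constant factor. If $k>\eps n$, then $M_p=mn$ and we store $A$. Otherwise run Algorithm~\ref{alg:main} with $\ell=k+\lceil k/\eps\rceil$ and $s=\lceil C_1mk/\eps\rceil$ for a large constant $C_1$. If $A=A_k$, Lemma~\ref{lem:sketch} gives $\tilde A=A$. Otherwise normalize $\norm{A-A_k}_p=1$. Then $\sigma_\ell(A)^p\le\eps/k$, so
\[
\norm{A-A_\ell}_F^2\le\sigma_\ell(A)^{2-p}\le(\eps/k)^{2/p-1}.
\]
Lemma~\ref{lem:sketch} gives $\nu\le(\eps/k)^{1/p}/\sqrt m$. As $m\ge k/\eps$ and $p\le2$, this is also at most $\eps/k^{1/2+1/p}$. Hence \eqref{eq:noise} holds and Lemma~\ref{lem:denoise} applies.
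\end{proof}

\begin{remark}\label{rem:random}
The free random string can be removed from all our algorithms by Newman's argument~\cite{New91}. The output depends on the stream only through the final matrix, which takes $2^{O(mn\log m)}$ values. By a Chernoff bound and a union bound, there is a fixed list of $O(mn\log m)$ strings such that, for every input, a random string from the list succeeds with probability at least $0.89$. Storing its index takes $O(\log m)$ bits. The list is not explicit, so the resulting algorithm is non-uniform.
\end{remark}

\section{Case $p>2$}\label{sec:large}
Only the tail estimate changes. The Clarkson--McCarthy inequality is reversed for $p>2$, and we replace it by a weighted second-order bound.

\begin{lemma}\label{lem:taylor}
Let $p>2$, and let $D$ have rank at most $q$ and norm at most $\tau$. For every matrix $T$ of the same size,
\[
\Phi(T+D)\le\Phi(T)+\ip{\nabla\Phi(T)}{D}+C\Big(q\tau^p+\norm{(TT^T)^{\frac{p-2}4}D}_F^2+\norm{D(T^TT)^{\frac{p-2}4}}_F^2\Big).
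\]
\end{lemma}
\begin{proof}
Let $\cT,\cD$ be the dilations, let $\cT_t=\cT+t\cD$ for $t\in[0,1]$, and let $f(x)=|x|^p$. The function $g(t)=\tr f(\cT_t)=2\Phi(T+tD)$ is twice continuously differentiable. In an eigenbasis of $\cT_t$, we have $g''(t)=\sum_{i,j}f'[\lambda_i,\lambda_j]\cD_{ij}^2$, where $f'[\cdot,\cdot]$ is the divided difference of $f'$~\cite[Section~V.3]{Bha97}. Since $f'[x,y]\le p(p-1)(|x|^{p-2}+|y|^{p-2})$, it follows that $g''(t)\le C\tr(|\cT_t|^{p-2}\cD^2)$.

Let $P_x$ be the spectral projection of $|\cT_t|$ onto $(x,\infty)$, and let $Q_x$ be that of $|\cT|$ onto $(x/2,\infty)$. The matrix $Z=P_x(I-Q_x)$ satisfies $\cT_tZ-Z\cT=tP_x\cD(I-Q_x)$. Also $\norm{\cT_tZ}_F\ge x\norm Z_F$ and $\norm{Z\cT}_F\le\frac x2\norm Z_F$, so $\norm Z_F\le\frac2x\norm{P_x\cD}_F$. For $x\ge4\tau$ we deduce
\[
\norm{P_x\cD}_F\le\norm{Q_x\cD}_F+\tau\norm Z_F\le\norm{Q_x\cD}_F+\tfrac12\norm{P_x\cD}_F,
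\]
and hence $\norm{P_x\cD}_F\le2\norm{Q_x\cD}_F$. Therefore
\[
\tr(|\cT_t|^{p-2}\cD^2)=\int_0^\infty(p-2)x^{p-3}\norm{P_x\cD}_F^2\,dx\le(4\tau)^{p-2}\norm{\cD}_F^2+2^p\tr(|\cT|^{p-2}\cD^2).
\]
The last trace is the sum of the two squared norms in the statement, and $\norm\cD_F^2\le2q\tau^2$. Taylor's theorem for $g$ completes the proof.
\end{proof}

The next lemma takes the place of Lemma~\ref{lem:tailsmall}.

\begin{lemma}\label{lem:taillarge}
Let $p>2$. Assume \eqref{eq:noise} and $\sigma\ge100\tau$. With probability at least $0.98$, the conclusion of Lemma~\ref{lem:iso} holds and $\Phi(\bar T+D)\le\Phi(\bar T)+C\eps$.
\end{lemma}
\begin{proof}
Let $W=(TT^T)^{(p-2)/4}$, $W'=(T^TT)^{(p-2)/4}$ and $\cW=\diag(W,W')$. For $\tilde A_k=U\Lambda V^T$ define
\[
\rho=\norm{WU_2\Lambda}_F^2+\norm{W'V_2\Lambda}_F^2=\norm{\cW Y_2\Lambda}_F^2 .
\]
Apply Lemma~\ref{lem:taylor} to $\bar T$ and $D$. The tail rows of $D$ are $-U_2\Lambda V^T$ and its tail columns are $-U\Lambda V_2^T$, so the two weighted terms sum to $\rho$. Since $\nabla\Phi(T)=pWTW'$, the first-order term is at most $p\norm T\norm{WU_2\Lambda}_F\norm{W'V_2}_F\le C\rho$. As $k\tau^p\le C\eps$, it remains to show that $\rho\le C\eps$.

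Put $\mu=\sum_{i>k}\sigma_i(A)^{p-2}$, so that $\mu\le n^{2/p}$ by H\"older's inequality. We have $\norm\cW_F^2\le2\mu$. We also have $(r-k)\norm\cW^2\le\mu$, because $\sigma_{k+1}(A),\dots,\sigma_r(A)\ge\norm T$. Define
\[
\zeta_j=\norm{\cW\cN^j\cC}_F\ \text{ if }r\le2k,\qquad\zeta_j=\sqrt k\,\norm{\cW\cN^j\cC}\ \text{ if }r>2k .
\]
The matrix $Y_1$ has $k$ columns and norm at most $\sqrt2$, so \eqref{eq:series} gives $\sqrt\rho\le\sqrt2\sum_j(2/\sigma)^j\zeta_j$.

Condition on $N$ with $\norm N\le\sigma/8$. If $r\le2k$, then $\E\zeta_j^2=\nu^2r\norm{\cW\cN^j}_F^2$. If $r>2k$, Lemma~\ref{lem:gauss}(ii) gives $\E\zeta_j^2\le Ck\nu^2(\norm\cW_F^2+r\norm\cW^2)\norm N^{2j}$, and $r\le2(r-k)$. In both cases $\E\zeta_j^2\le Ck\nu^2\mu(\sigma/8)^{2j}$. By Markov's inequality, outside a further event of probability $0.01$,
\[
\rho\le Ck\nu^2n^{2/p}\le C\,\frac km\Big(\frac{\eps n}k\Big)^{2/p}\le C\eps,
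\]
where the last step uses $\eps n\ge k$, $p>2$ and $n\le m$.
\end{proof}

\begin{theorem}\label{thm:large}
Let $p>2$. There is a one-pass algorithm that uses $O(M_p\log m)$ bits and satisfies \eqref{eq:goal} with probability at least $0.9$.
\end{theorem}
\begin{proof}
With Lemma~\ref{lem:taillarge} replacing Lemma~\ref{lem:tailsmall}, the proof of Lemma~\ref{lem:denoise} applies to $p>2$. As in Theorem~\ref{thm:small}, we may assume $k\le\eps n$ and $\norm{A-A_k}_p=1$. Then $\norm{A-A_k}_F^2\le n^{1-2/p}$. Run Algorithm~\ref{alg:main} with $\ell=k$ and
\[
s=\big\lceil C_1n^{1-2/p}\big(m(k/\eps)^{2/p}+k^{1+2/p}/\eps^2\big)\big\rceil\ge mk .
\]
For large $C_1$, Lemma~\ref{lem:sketch} gives \eqref{eq:noise}. The theorem follows by rescaling $\eps$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
We first give a reduction that works for any factor $\alpha\in[1,m]$ and any unitarily invariant norm $\un\cdot$, normalized so that $\un{e_1e_1^T}=1$. Call a rank-$k$ projection $P$ \emph{good} for $A$ if
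\[
\un{(I-P)A}\le\alpha\un{A-A_k}+1/m .
\]
If the range of $P$ contains the columns of $X$, then $\un{(I-P)A}\le\un{A-X}$. So it suffices to consider algorithms that output a projection $P$ for which $PA$ is an $\alpha$-approximation with probability at least $2/3$.

\begin{lemma}\label{lem:direct}
Let $G\in\R^{m\times n}$ have independent centered Gaussian entries, possibly with different or zero variances. Let $\Omega_1,\Omega_2,\dots$ be disjoint sets of positions, and let $S_j$ be an independent copy of $G$ with all entries outside $\Omega_j$ set to zero. For fixed matrices $J_j$ and numbers $t_j\ge1$, let
\[
A^{(j)}=J_j+G+\sqrt{t_j}\,S_j,
\]
and assume that its entries have means and standard deviations of magnitude at most $m^2$. Suppose that every random $P$ that is good for $A^{(j)}$ with probability at least $0.65$ satisfies $I(S_j;P)\ge\iota_j$. Then every one-pass $\alpha$-approximation algorithm uses at least $c\log m\sum_j\iota_j/t_j$ bits.
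\end{lemma}
\begin{proof}
Let $\omega$ be the random string of the algorithm and let $q=m^{11}$. For a real matrix $Z$, let $f(Z)$ be the memory state after the entries of $\lfloor Z\bmod q\rfloor$ are inserted in a fixed order. Let $R$ be uniform on $[0,q)^{m\times n}$. For a random matrix $Z$ independent of $(R,\omega)$, define
\[
h(Z)=H\big(f(R+Z)\mid R,\omega\big).
\]
This depends only on the law of $Z$, and lies between $0$ and the space of the algorithm.

Let $S,Z,Z',R,\omega$ be independent. Since $(R+S)\bmod q$ is uniform and independent of $(S,Z,\omega)$, we have $H(f(R+Z+S)\mid R,S,\omega)=h(Z)$. Thus
\[
\partial(S\mid Z):=h(Z+S)-h(Z)=I\big(S;f(R+Z+S)\mid R,\omega\big)\ge0 .
\]
Conditioning on $Z'$, which is independent of $S$, can only increase information about $S$. After conditioning, $Z'$ can be absorbed into $R$. Hence
\begin{equation}\label{eq:submod}
\partial(S\mid Z+Z')\le I\big(S;f(R+Z'+Z+S)\mid R,Z',\omega\big)=\partial(S\mid Z).
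\end{equation}

Fix $j$ and a scale $\lambda\in[m^5,m^6]$. Starting from the state $f(R+\lambda G+\lambda\sqrt{t_j}S_j)$, continue the stream by adding $\lfloor\lambda J_j\rfloor-\lfloor R\rfloor$. All entries stay below $m^{12}$ in absolute value. The reduction modulo $q$ affects some entry with probability at most $m^2\cdot m^8/q=1/m$. Otherwise the final matrix differs from $\lambda A^{(j)}$ by at most $2$ in each entry, hence by at most $2m^2$ in norm. Since $2m^2(1+\alpha)/\lambda\le1/m$, the output is good for $A^{(j)}$ with probability at least $2/3-1/m\ge0.65$. It is a function of the starting state, $R$ and $\omega$, so
\[
\iota_j\le\partial\big(\lambda\sqrt{t_j}S_j\mid\lambda G\big)\le\lceil2t_j\rceil\,\partial\big(\lambda S_j/\sqrt2\mid\lambda G\big).
\]
For the second inequality, raise $t_j$ to $\lceil2t_j\rceil/2$, which cannot decrease $h$. Then write the signal as a sum of $\lceil2t_j\rceil$ independent copies of $\lambda S_j/\sqrt2$ and apply \eqref{eq:submod} to each.

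We can build $\lambda G$ in law from $\lambda G/\sqrt2$ by adding the matrices $\lambda S_j/\sqrt2$ one at a time, followed by noise on the remaining positions. Every partial sum is an independent summand of $\lambda G$, so \eqref{eq:submod} gives
\[
h(\lambda G)-h(\lambda G/\sqrt2)\ge\sum_j\partial\big(\lambda S_j/\sqrt2\mid\lambda G\big)\ge\sum_j\frac{\iota_j}{3t_j}.
\]
Sum over $\lambda=2^{i/2}m^5$ for $0\le i\le2\log_2m$. The left-hand side telescopes.
\end{proof}

Our first hard instance plants $k$ heavy columns. A projection that captures them must carry a lot of information.

\begin{lemma}\label{lem:capture}
Let $S\in\R^{m\times k}$ be standard Gaussian. If $P$ is a random rank-$k$ projection with $\norm{(I-P)S}_1\le k\sqrt m/20$ with probability at least $0.62$, then $I(S;P)\ge cmk$.
\end{lemma}
\begin{proof}
With probability at least $0.6$ we also have $\norm S\le3\sqrt m$, and then $\norm{(I-P)S}_F^2\le mk/4$. For fixed $P$ this squared norm is chi-squared with $(m-k)k\ge mk/2$ degrees of freedom, so it is at most $mk/4$ with probability at most $e^{-mk/32}$. Apply Lemma~\ref{lem:fano}.
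\end{proof}

For the rest of the section the norm is $\norm\cdot_p$ and $\alpha=1+\eps$.

\begin{lemma}\label{lem:heavy}
For every $p\ge1$ and every integer $d\in[k,n]$, the space is at least $c\,md\log m/(1+\eps d/k)^{2/p}$.
\end{lemma}
\begin{proof}
Let $G$ be standard Gaussian on the first $d$ columns and zero elsewhere. Let the $\Omega_j$ be $\lfloor d/k\rfloor$ disjoint groups of $k$ of these columns. Take $J_j=0$ and $t_j=t=L^2(1+\eps d/k)^{2/p}$ for a large constant $L$. After permuting columns, $A=A^{(j)}$ has the form $(A'\ A'')$. Here $A'=G'+\sqrt tS$ has $k$ columns, and $G'$ and $A''$ are submatrices of $G$.

With probability at least $0.62$, $P$ is good and $\norm G\le3\sqrt m$. Split $B=(I-P)A$ into a head and a tail. The head satisfies $\norm B_{(p,k)}\ge\norm{(I-P)A'}_p$, and the tail satisfies $\sigma_i(B)\ge\sigma_i((I-P)A'')\ge\sigma_{i+k}(A'')$. Therefore
\[
\Phi(B)\ge\Phi((I-P)A')+\Phi(A'')-2k(3\sqrt m)^p .
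\]
On the other hand $\norm{A-A_k}_p\le\norm{A''}_p\le3\sqrt m\,d^{1/p}$, and $P$ is good, so
\[
\Phi(B)\le\Phi(A'')+C(\eps+1/m)\,dm^{p/2}.
\]
Hence $\norm{(I-P)A'}_p\le C\sqrt m(k+\eps d)^{1/p}$. Since $\norm{G'}_p\le3\sqrt m\,k^{1/p}$, we obtain
\[
\norm{(I-P)S}_1\le k^{1-1/p}\norm{(I-P)S}_p\le Ck\sqrt m/L .
\]
For large $L$, Lemma~\ref{lem:capture} gives $\iota_j=cmk$. The result follows from Lemma~\ref{lem:direct}.
\end{proof}

Our second instance has $2k$ large singular values, and a hidden signal breaks the tie among them.

\begin{lemma}\label{lem:tie}
For every $p>2$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$, the space is at least $c\min\{mn,\ n^{1-2/p}k^{1+2/p}/\eps^2\}\log m$.
\end{lemma}
\begin{proof}
Let $G$ be standard Gaussian. Let the $\Omega_j$ be $\lfloor m/2k\rfloor\lfloor n/2k\rfloor\ge mn/(16k^2)$ disjoint blocks of size $2k\times2k$. Let $J_j$ equal $\sigma I_{2k}$ on $\Omega_j$ and zero elsewhere, and let $t_j=t$, where
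\[
\sigma=L_2\sqrt m\,(n/k)^{1/p},\qquad\sqrt t=L_1\big(1+\eps\sigma/\sqrt k\big).
\]
We first choose a large $L_1$ and a small $\delta>0$, and then a large $L_2$ and a small $\eps_0$. The constants $C$ below do not depend on these choices. By Lemma~\ref{lem:direct} it suffices to prove that $\iota_j=ck^2$ is valid, because $mn/t\ge c\min\{mn,\,mnk/(\eps\sigma)^2\}$.

By symmetry, assume that $\Omega_j$ is the top left block, and pad $2k\times2k$ matrices with zeros. Write $S=S_j$, $A^0=\sigma I_{2k}+G$ and $A=A^0+\sqrt tS$. Apply Lemma~\ref{lem:iso} to $A^0$, with $\Sigma=\sigma I_{2k}$, $T=0$, $\nu=1$ and $\tau=5\sqrt m$. Its conclusion holds with probability at least $0.99$.

With probability at least $0.98$ we have $\norm S\le C\sqrt k$, and some rank-$k$ projection $\Pi$ on $\R^{2k}$ satisfies
\begin{equation}\label{eq:spread}
\ip{\Pi-\tfrac12I_{2k}}{S}\ge2c_0k^{3/2}
\end{equation}
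for an absolute constant $c_0>0$. Indeed, split $S$ into $k\times k$ blocks and put $Z=S_{12}+S_{21}^T$. Let $O$ be the orthogonal polar factor of $Z$ and take $\Pi=\frac12\left(\begin{smallmatrix}I&O\\O^T&I\end{smallmatrix}\right)$. The left-hand side of \eqref{eq:spread} is $\frac12\norm Z_1\ge\frac12\norm Z_F^2/\norm Z$, and $\norm Z_F^2\ge ck^2$ with probability at least $0.99$. So with probability at least $0.6$, all these events hold and $P$ is good. Assume this from now on.

\emph{The noise $G$ does not break the tie.} Let $(u,x,v)$ be one of the top $2k$ singular triples of $A^0$. It is a leading system, so Lemma~\ref{lem:iso}(b),(c) give
\[
a(x)\norm{u_1}=(\sigma+O(\sqrt k))\norm{v_1},\qquad b(x)\norm{v_1}=(\sigma+O(\sqrt k))\norm{u_1}.
\]
Thus $\sqrt{a(x)b(x)}=\sigma+O(\sqrt k)$. Since $(\sqrt{ab})'\ge(a+b)/(2\sqrt{ab})\ge1$, we conclude that $\sigma_1(A^0)-\sigma_{2k}(A^0)\le C\sqrt k$.

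Choose an orthonormal basis $U$ of the span of the top $2k$ left singular vectors so that $U_1$ is positive semidefinite. By (b), $\norm{U-\binom I0}\le8\tau/\sigma$. Let $P_*=U\Pi U^T$. The matrix $(I-P_*)A^0$ is the sum of $A^0-A^0_{2k}$ and a matrix of rank at most $k$ and norm at most $\sigma_1(A^0)$. These two summands have orthogonal row spaces and orthogonal column spaces. Hence
\begin{equation}\label{eq:tie}
\Phi((I-P_*)A^0)\le\Phi(A^0-A^0_k)+Ck^{3/2}\sigma^{p-1}\le\Phi((I-P)A^0)+Ck^{3/2}\sigma^{p-1}.
\end{equation}

\emph{The signal $S$ does.} The map $\nabla\Phi(B)=pB(B^TB)^{p/2-1}$ is uniformly continuous in operator norm on $\{\norm B\le2\}$, with a modulus that does not depend on the dimensions. To see this, approximate $x^{p/2-1}$ uniformly on $[0,4]$ by a polynomial. Define $\Gamma(P)=\nabla\Phi((I-P)I_{2k})/p$, which depends only on $P$ and has norm at most $1$. We can make $\tau/\sigma$ and $\sqrt{tk}/\sigma=L_1(\sqrt k/\sigma+\eps)$ as small as we like by the choice of $L_2$ and $\eps_0$. By homogeneity, we can therefore ensure that
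\[
\Big\|\frac{\nabla\Phi((I-P)A^0)}{p\sigma^{p-1}}-\Gamma(P)\Big\|\le\delta,\qquad
\Big\|\frac{\nabla\Phi((I-P_*)A)}{p\sigma^{p-1}}-(I_{2k}-\Pi)\Big\|\le\delta .
\]
For any projection $Q$, the function $B\mapsto\Phi((I-Q)B)$ is convex with gradient $\nabla\Phi((I-Q)B)$. Using also $\norm S_1\le Ck^{3/2}$, we get
\begin{align*}
\Phi((I-P)A)&\ge\Phi((I-P)A^0)+p\sigma^{p-1}\sqrt t\,\big(\ip{\Gamma(P)}{S}-C\delta k^{3/2}\big),\\
\Phi((I-P_*)A)&\le\Phi((I-P_*)A^0)+p\sigma^{p-1}\sqrt t\,\big(\ip{I_{2k}-\Pi}{S}+C\delta k^{3/2}\big).
\end{align*}
Since $P$ is good and $\norm A_p\le Ck^{1/p}\sigma$, we also have
\[
\Phi((I-P)A)\le\Phi((I-P_*)A)+C\eps k\sigma^p+Ck\sigma^{p-1}.
\]
Combine these three inequalities with \eqref{eq:tie} and divide by $p\sigma^{p-1}\sqrt t$. This gives
\[
\ip{\Gamma(P)}{S}\le\ip{I_{2k}-\Pi}{S}+C(\delta+1/L_1)k^{3/2}.
\]
For small $\delta$ and large $L_1$, \eqref{eq:spread} now yields
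\[
\ip{\Gamma(P)-\tfrac12I_{2k}}{S}\le-c_0k^{3/2}.
\]
For fixed $P$ the left-hand side is a centered Gaussian of variance at most $5k$, so this event has probability at most $\frac12e^{-c_0^2k^2/10}$. Lemma~\ref{lem:fano} gives $I(S;P)\ge ck^2$.
\end{proof}

Together, the two instances match our algorithms.

\begin{theorem}\label{thm:lower}
Let $p\ge1$. Every algorithm for the problem in Definition~\ref{def:problem} uses $\Omega(M_p\log m)$ bits. The same holds if it only outputs a rank-$k$ projection $P$ such that $X=PA$ satisfies \eqref{eq:goal}.
\end{theorem}
\begin{proof}
For $p\le2$, apply Lemma~\ref{lem:heavy} with $d=\min\{n,\lceil k/\eps\rceil\}$. For $p>2$, Lemma~\ref{lem:heavy} with $d=n$ gives the first term of $M_p$, capped at $mn$. Lemma~\ref{lem:tie} gives the second, capped at $mn$, when $\eps\le\eps_0$. When $\eps>\eps_0$, the second term is at most a constant times the first.
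\end{proof}

\begin{remark}
The number of non-adaptive real linear measurements needed for \eqref{eq:goal} is also $\Theta(M_p)$. Algorithm~\ref{alg:main} gives the upper bound. For the lower bound, restrict $s$ measurements to the support of $G$ and orthonormalize them. If $F_j$ consists of the columns of the measurement matrix indexed by $\Omega_j$, the information revealed about $S_j$ is $\frac12\log\det(I+t_jF_jF_j^T)\le\frac12t_j\norm{F_j}_F^2$. Averaging over the choice of measurements and summing over $j$ gives $s\ge2\sum_j\iota_j/t_j$.
\end{remark}

\section{Generalization}\label{sec:general}
Let $\un\cdot$ be any unitarily invariant norm, normalized as in Section~\ref{sec:lower}. For $x\in\R^n$, write $\un x$ for the norm of the matrix with diagonal $x$. Let $\varphi$ be the norm of a vector with $k$ ones and $n-k$ zeros, and define
\[
d_*=\max\big\{\norm x_2^2:\ x\in\R^n,\ \norm x_\infty\le1,\ \un x\le\varphi\big\}\in[k,n].
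\]
This one number governs the complexity of the problem. For the upper bound a deterministic form of Lemma~\ref{lem:head} suffices.

\begin{lemma}\label{lem:det}
For all $A$ and $E$, $\un{A-(A+E)_k}\le\un{A-A_k}+7\varphi\norm E$.
\end{lemma}
\begin{proof}
Let $P,Q$ be the projections onto the top $k$ left and right singular vectors of $A+E$. Put $K=PAQ$ and $K'=(I-P)A(I-Q)$. Then $\Delta=A-K-K'=-PE(I-Q)-(I-P)EQ$ satisfies $\un\Delta\le2\varphi\norm E$. Weyl's inequality gives $\norm{K'}\le\sigma_k(K)+2\norm E$. Raise the $k$ singular values of $K$ by $2\norm E$ to obtain $K''$, as in Lemma~\ref{lem:head}. By Mirsky's theorem,
\[
\un{K'}\le\un{K'+K''-A_k}\le\un{A-A_k}+4\varphi\norm E .
\]
The lemma follows because $A-(A+E)_k=K'+\Delta-PEQ$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $m\ge n\ge2k$ and $\alpha\ge2$. The one-pass space complexity of finding $X$ of rank at most $k$ with $\un{A-X}\le\alpha\un{A-A_k}$ is $\Theta\big(m(k+d_*/\alpha^2)\log m\big)$ bits, with absolute implied constants.
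\end{theorem}
\begin{proof}
For the upper bound, run Algorithm~\ref{alg:main} with $\ell=2k$ and $s=\lceil C_1md_*/(\alpha-1)^2\rceil$. As before we may assume $A\ne A_k$ and normalize $\un{A-A_k}=\varphi$. Then $\sigma_{2k}(A)\le1$, so the singular values of $A-A_{2k}$ form a feasible vector in the definition of $d_*$. Hence $\norm{A-A_{2k}}_F^2\le d_*$. By Lemmata~\ref{lem:sketch} and~\ref{lem:gauss}(i), with probability at least $0.9$ we have $\norm{\tilde A-A}\le C\sqrt{md_*/s}\le(\alpha-1)/7$. Now apply Lemma~\ref{lem:det}.

For the lower bound, first consider matrices whose only nonzero columns are $\binom{I_k}{Z}$, with $Z\in\{1,\dots,m\}^{(m-k)\times k}$. They have rank $k$ and distinct column spaces, so a correct output determines $Z$. Some random string succeeds on two thirds of them, which forces $\Omega(mk\log m)$ bits.

We may now assume $d_*/\alpha^2\ge k$, so $\alpha\le\sqrt n$ and $d_*\ge4k$. Let $x_1\ge\dots\ge x_n\ge0$ attain $d_*$. For each $j\le n/k$ with $x_{jk}>0$, let $\Omega_j$ be the $j$-th group of $k$ columns, and give the entries of $G$ in $\Omega_j$ standard deviation $x_{jk}$. All other entries are zero. Then $\un G\le3\sqrt m\,\un x\le3\varphi\sqrt m$ except with probability $e^{-m/2}$.

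Take $J_j=0$ and $t_j=(120\alpha/x_{jk})^2$. Then $A^{(j)}=G+120\alpha S$, where $S$ is standard Gaussian on $k$ columns. Its optimal error is at most $\un G$, so a good $P$ satisfies
\[
120\alpha\,\un{(I-P)S}\le(\alpha+1)\un G+1/m\le6\alpha\varphi\sqrt m .
\]
Averaging the top $k$ singular values shows that $\norm B_1\le k\un B/\varphi$ whenever $\rk B\le k$. Hence $\norm{(I-P)S}_1\le k\sqrt m/20$, and Lemma~\ref{lem:capture} gives $\iota_j=cmk$. Finally $k\sum_jx_{jk}^2\ge\sum_{i>k}x_i^2\ge d_*/2$, so Lemma~\ref{lem:direct} gives $\Omega(md_*\alpha^{-2}\log m)$ bits.
\end{proof}

The parameter $d_*$ is easy to compute for the usual norms. It equals $k$ for the Schatten $p$-norm with $p\le2$, it equals $n^{1-2/p}k^{2/p}$ for $p>2$, and it equals $n$ for the operator norm. For the Ky Fan norm $\norm\cdot_{(1,q)}$ with $k\le q\le n$, it is $\Theta(k+nk^2/q^2)$.

\begin{thebibliography}{BWZ16}

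\bibitem[AM07]{AM07} D.~Achlioptas and F.~McSherry. Fast computation of low-rank matrix approximations. \emph{J. ACM}, 54(2), 2007.

\bibitem[BCW22]{BCW22} A.~Bakshi, K.~L. Clarkson and D.~P. Woodruff. Low-rank approximation with $1/\epsilon^{1/3}$ matrix-vector products. In \emph{STOC}, 2022. arXiv:2202.05120.

\bibitem[BN12]{BN12} F.~Benaych-Georges and R.~R. Nadakuditi. The singular values and vectors of low rank perturbations of large rectangular random matrices. \emph{J. Multivariate Anal.}, 111, 2012.

\bibitem[Bha97]{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem[BWZ16]{BWZ16} C.~Boutsidis, D.~P. Woodruff and P.~Zhong. Optimal principal component analysis in distributed and streaming models. In \emph{STOC}, 2016. arXiv:1504.06729.

\bibitem[CK18]{CK18} A.~Carpentier and A.~K.~H. Kim. An iterative hard thresholding estimator for low rank matrix recovery with explicit limiting distribution. \emph{Statistica Sinica}, 28, 2018.

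\bibitem[CW09]{CW09} K.~L. Clarkson and D.~P. Woodruff. Numerical linear algebra in the streaming model. In \emph{STOC}, 2009.

\bibitem[DWS17]{DWS17} S.~S. Du, Y.~Wang and A.~Singh. On the power of truncated SVD for general high-rank matrix estimation problems. In \emph{NIPS}, 2017. arXiv:1702.06861.

\bibitem[JLY26]{JLY26} C.~Jiang, Y.~Liu and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.

\bibitem[KW23]{KW23} P.~Kacham and D.~P. Woodruff. Lower bounds on adaptive sensing for matrix recovery. In \emph{NeurIPS}, 2023. arXiv:2311.17281.

\bibitem[KV83]{KV83} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11(3), 1983.

\bibitem[LNW14]{LNW14} Y.~Li, H.~L. Nguyen and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In \emph{STOC}, 2014.

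\bibitem[LW20]{LW20} Y.~Li and D.~P. Woodruff. Input-sparsity low rank approximation in Schatten norm. In \emph{ICML}, 2020.

\bibitem[Mad08]{Mad08} M.~Madiman. On the entropy of sums. In \emph{IEEE Information Theory Workshop}, 2008.

\bibitem[McC67]{McC67} C.~A. McCarthy. $c_p$. \emph{Israel J. Math.}, 5, 1967.

\bibitem[New91]{New91} I.~Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39(2), 1991.

\bibitem[OVW18]{OVW18} S.~O'Rourke, V.~Vu and K.~Wang. Matrices with Gaussian noise: optimal estimates for singular subspace perturbation. arXiv:1803.00679, 2018.

\bibitem[PW11]{PW11} E.~Price and D.~P. Woodruff. $(1+\epsilon)$-approximate sparse recovery. In \emph{FOCS}, 2011.

\bibitem[PX24]{PX24} E.~Price and Z.~Xun. Spectral guarantees for adversarial streaming PCA. In \emph{FOCS}, 2024. arXiv:2408.10332.

\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

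\end{thebibliography}
\end{document}
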